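\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mB}{\mathbb B}
\newcommand{\mC}{\mathbb C}
\newcommand{\mP}{\mathbb P}
\newcommand{\mR}{\mathbb R}
\newcommand{\mX}{\mathbb X}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mcF}{\mathcal F}
\newcommand{\mcP}{\mathcal P}
\newcommand{\mcX}{\mathcal X}
\newcommand{\mcY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[A Weierstrass theorem for complete intersections]{A Weierstrass approximation theorem for real complete intersections}
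\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ and $X$ be the real loci of smooth projective real varieties. The approximation problem of real algebraic geometry asks which smooth maps $B\to X$ are limits of regular maps. We solve it when $X$ comes from a smooth complete intersection whose dimension is large in terms of its multidegree and of $\dim B$. A map is such a limit if and only if it pulls the hyperplane class back to an algebraic class. In particular the mod $2$ homology of $X$ in low degrees is represented by algebraic cycles.

The result is deduced from Theorem \ref{torus} on polynomial systems over a torus with constant leading forms of high rank: every nonsingular smooth solution is a limit of exact solutions in trigonometric polynomials.
\end{abstract}

\maketitle

\section{Introduction}
Varieties are defined over $\mR$. If $\mX$ is a variety then $X$ stands for $\mX(\mR)$ with its Euclidean topology. Throughout, $c,k,m\geq 1$ and $d\geq 2$ are integers, and $\mB$ is a smooth projective variety of dimension $\leq m$. By resolution of singularities, every compact nonsingular real algebraic set of dimension $\leq m$ is biregular to some such $B$.

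\begin{definition}
\begin{enumerate}
\item A map $B\to X$ is \emph{regular} if it is induced by a rational map defined at all real points of $\mB$.
\item A smooth map $B\to X$ is \emph{approximable} if it is a $C^\infty$-limit of regular maps.
\item A class in $H^1(B,\mZ/2)$ is \emph{algebraic} if it is the pull-back of the hyperplane class under a regular map $B\to\mP^M(\mR)$ for some $M$. These are the classes dual to real divisors \cite[Chapter 12]{BCR}.
\end{enumerate}
\end{definition}

\begin{remark}\label{necessary}
An approximable map is homotopic to a regular one. If $\mX\subset\mP^n$ has hyperplane class $H\in H^1(X,\mZ/2)$ and $\phi:B\to X$ is homotopic to a regular map, then $\phi^\star H$ is algebraic.
\end{remark}

In general there are further obstructions, even for quadrics.

\begin{example}\label{spheres}
For odd $p,q$, every regular map $S^p\times S^q\to S^{p+q}$ is null-homotopic \cite{BK87}. So a map of degree one is not approximable, although $H=0$.
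\end{example}

We show that they disappear for complete intersections of large dimension.

\begin{theorem}\label{main}
Let $\mX\subset\mP^n$ be a smooth complete intersection of $c$ hypersurfaces of degrees $\leq d$, with
\[
\dim\mX\geq 4\big(c\,2^{(7m+3)d}\big)^{d+1}.
\]
For a smooth map $\phi:B\to X$ the following are equivalent.
\begin{enumerate}
\item $\phi$ is approximable.
\item $\phi$ is homotopic to a regular map.
\item $\phi^\star H$ is algebraic.
\end{enumerate}
\end{theorem}

Nothing is assumed about the shape of $X$. It may be disconnected, and it need not contain a real line. Example \ref{spheres} shows that the bound has to grow with $m$. We do not determine the optimal rate.

\begin{question}
For fixed $c,d$, does Theorem \ref{main} hold with a bound linear in $m$?
\end{question}

Theorem \ref{main} follows from a statement about equations with parameters. Let $V$ be a finite dimensional real vector space.

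\begin{definition}[Rank\footnote{This is the invariant used by Birch \cite{Birch}.}]
Let $g$ be a form of degree $e\geq1$ on $V_\mC$. Its \emph{rank} is the codimension of $\{x:dg(x)=0\}$. Thus the zero form has rank $0$, and a nonzero linear form has rank $\infty$. The rank of an indexed collection of forms of prescribed degrees is the least rank of a nontrivial complex linear combination of members of equal degree.
\end{definition}

\begin{definition}
\begin{enumerate}
\item A \emph{system} over $B$ is a tuple $P=(P_1,\dots,P_c)$ of polynomials $P_i(b,x)$ in $x\in V$, of degrees $2\leq d_i\leq d$, whose coefficients are regular functions of $b\in B$ and whose leading forms $f_i(x)$ do not depend on $b$. Its rank is the rank of $(f_1,\dots,f_c)$.
\item A \emph{solution} is a map $\phi:B\to V$ with $P(b,\phi(b))\equiv0$. It is \emph{nonsingular} if $d_xP(b,\phi(b)):V\to\mR^c$ is onto for all $b$.
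\item We put $r_0(k,c,d)=4(c\,8^{kd})^{d+1}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{systems}
If a system over $B$ has rank $>r_0(2m+1,c,d)$, then each of its nonsingular smooth solutions is a $C^\infty$-limit of regular solutions.
\end{theorem}

The essential case is that of the torus $T=\{b\in\mC^k:|b_j|=1\}$, where no denominators are needed.

\begin{theorem}\label{torus}
Let $P$ be a system over $T$ of rank $>r_0(k,c,d)$ whose coefficients are real trigonometric polynomials. Then each nonsingular smooth solution is a $C^\infty$-limit of solutions in real trigonometric polynomials.
\end{theorem}

The proof of Theorem \ref{torus} has two steps. In the first we join the moving real point $\phi(b)$ to a fixed configuration of complex points by a cubical complex of linear spaces on which the homogenized equations vanish.

\begin{definition}
\begin{enumerate}
\item Let $E=\mC\one\oplus V_\mC$. For $b\in T$, let $F_i$ be the symmetric $d_i$-linear form on $E$ with $F_i(\one+x,\dots,\one+x)=P_i(b,x)$. We omit $b$ from the notation. The restriction of $F_i$ to $V_\mC$ does not depend on $b$.
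\item Let $\Xi=\{-3,\dots,3\}^k$. A point $\xi\in\Xi$ is \emph{outer} if $|\xi|_\infty=3$, and \emph{inner} if $0<|\xi|_\infty<3$.
\item A \emph{cell} is a product of $k$ intervals, each equal to $[-3,-1]$, $[-1,0]$, $[0,1]$ or $[1,3]$.
\item An \emph{index} is a pair $(i,\beta)$, where $\beta$ is a multiset of $d_i-1$ points of $\Xi$. It is \emph{outer} if all these points are outer.
\item Given vectors $u_\xi$ and a multiset $\beta$, we write $u^\beta$ for the list $(u_\xi)_{\xi\in\beta}$, with repetitions.
\end{enumerate}
\end{definition}

No cell contains both $\xi$ and $-\xi$ for $\xi\neq0$. No cell contains both $0$ and a point $s$ with $|s|_\infty\geq2$.

\begin{definition}\label{net}
Let $\phi$ be a real-analytic solution of a system over $T$. A \emph{net} through $\phi$ consists of $u_0=\one+\phi$ and real-analytic maps $u_\xi:T\to V_\mC$, $0\neq\xi\in\Xi$, with the following properties.
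\begin{enumerate}
\item $u_{-\xi}=\bar u_\xi$, and $u_\xi$ is constant for outer $\xi$.
\item $F_i(u^\beta)=0$ for every multiset $\beta$ of $d_i$ points of $\Xi$ lying in one cell.
\item For every index $(i,\beta)$ there is a real-analytic map $v=v_{i\beta}:T\to V_\mC$ such that for all indices $(j,\gamma)$
\begin{equation}\label{dual}
F_j(u^\gamma,v)=\begin{cases}1&\text{if }(j,\gamma)=(i,\beta),\\0&\text{otherwise.}\end{cases}
\end{equation}
\item For every outer index $(i,\beta)$ there is a constant vector $v=v'_{i\beta}\in V_\mC$ which satisfies \eqref{dual} whenever $\gamma$ lies in a cell not containing $0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{exist}
Under the assumptions of Theorem \ref{torus}, each nonsingular smooth solution is a $C^\infty$-limit of real-analytic solutions through which there is a net.
\end{proposition}

In the second step we use the $u_\xi$ as amplitudes of small waves of frequencies $N\xi$. This gives an approximate solution at which Newton's method can be run inside a fixed finite dimensional space of trigonometric polynomials.

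\begin{proposition}\label{newton}
Let $P$ be a system over $T$ whose coefficients are real trigonometric polynomials. If there is a net through a solution $\phi$, then $\phi$ is a $C^\infty$-limit of solutions in real trigonometric polynomials.
\end{proposition}

The two propositions give Theorem \ref{torus}. We pass from it to Theorem \ref{systems} in Section \ref{base}.

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{systems}]
By Remark \ref{necessary} only $(3)\Rightarrow(1)$ needs proof. After eliminating linear equations, $\mX$ is given by forms $f_i$ on $V=\mR^{n+1}$ of degrees $2\leq d_i\leq d$. (If no equation remains, use the classical Weierstrass theorem in place of Theorem \ref{systems} below.) Let $g$ be a nontrivial combination of some $f_i$ of equal degree. Since $\mX$ is smooth, the cone $\{dg=0\}$ meets the cone over $\mX_\mC$ only at $0$. Hence $g$ has rank $\geq\dim\mX+1$.

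Choose a regular map $\psi:B\to\mP^M(\mR)$ which pulls the hyperplane class back to $\phi^\star H$. If $M>m$ then $\psi$ misses a point, from which we can project. So we may take $M=m$. The orthogonal projector $\pi_b$ of $\mR^{m+1}$ onto the line $\psi(b)$ is a regular function of $b$. The line bundles defined by $\psi$ and $\phi$ are smoothly isomorphic. So there is a smooth map $\Phi_0:B\to\operatorname{Hom}(\mR^{m+1},V)$ such that $\Phi_0(b)=\Phi_0(b)\pi_b$ has image $\phi(b)$.

Take as unknowns a linear map $\Phi:\mR^{m+1}\to V$ and forms $y_i$ of degree $d_i$ on $\mR^{m+1}$. Consider the identities
\begin{equation}\label{twist}
f_i(\Phi z)+y_i(z)-y_i(\pi_bz)=0,\qquad z\in\mR^{m+1}.
\end{equation}
Their coefficients in $z$ form a system over $B$ with at most $c(m+1)^d\leq c\,2^{md}$ equations. The leading forms are the coefficients of the $f_i(\Phi z)$.

Let $G$ be a nontrivial combination of leading forms of equal degree. For general $t\in\mC^{m+1}$, the restriction of $G$ to the subspace of matrices $(t_0x,\dots,t_mx)$, $x\in V_\mC$, is a nontrivial combination of the $f_i(x)$. The codimension of the cone $\{dG=0\}$ is at least the codimension, within this subspace, of its intersection with it. So the system has rank at least
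\[
\dim\mX+1>r_0(2m+1,c\,2^{md},d).
\]

The pair $(\Phi_0,0)$ solves \eqref{twist}, and it is nonsingular. Indeed, varying $y_i$ produces all forms vanishing on the line $\psi(b)$. Since $\mX$ is smooth, varying $\Phi$ produces arbitrary values at a generator of this line.

By Theorem \ref{systems} there are regular solutions $(\Phi,y)$ arbitrarily close to $(\Phi_0,0)$. Taking $z\in\psi(b)$ in \eqref{twist}, we see that $b\mapsto\operatorname{Im}(\Phi(b)\pi_b)$ is a regular map to $X$. These maps converge to $\phi$.
\end{proof}

\begin{remark}
Approximable maps into Grassmannians, and into $S^1$, $S^2$ and $S^4$, are described in \cite[Chapter 13]{BCR}. For homogeneous targets the equivalence of (1) and (2) was proved in \cite{BK22}. Maps from curves were approximated by Bochnak and Kucharz \cite{BK99} for rational targets. Benoist and Wittenberg \cite{BW} raised the question for all rationally connected targets and settled it for, among others, cubic hypersurfaces and intersections of two quadrics. Theirs is the closest earlier work that we know.

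Our main concern is $\dim B\geq2$. There we know no earlier cohomological description of the approximable maps for general hypersurfaces of degree $\geq3$. Very general hypersurfaces of degree $\geq4$ are not stably rational in any positive dimension \cite{Hot,BBPZ}, so results for rational targets do not apply to them.
\end{remark}

\begin{remark}
Solving equations in polynomials of bounded degree, with more unknown coefficients than conditions, goes back to Tsen and Lang \cite{Lang}. For $k=1$ a net is a pair of conjugate chains attached to a real point, as in Koll\'ar's construction of rational curves over local fields \cite{Kol}. The convex weights in Section \ref{fourier} are those of Viro's patchworking \cite{Viro}. Kazhdan and Ziegler \cite{KZ} showed, for the Schmidt rank, that the coefficients of $f(\Phi z)$ inherit high rank from $f$, by restricting to a diagonal. We used this device above, and use it again in Appendix \ref{rank}.
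\end{remark}

Here is an application to algebraic cycles.

\begin{corollary}
Let $\mX$ be as in Theorem \ref{main} and $1\leq j\leq m$. Every continuous map $S^j\to X$ is homotopic to a regular map. Every class in $H_j(X,\mZ/2)$ is the class of a real algebraic cycle.
\end{corollary}

\begin{proof}
The first statement holds because all of $H^1(S^j,\mZ/2)$ is algebraic. By Thom \cite{Thom}, a class in $H_j(X,\mZ/2)$ has the form $\phi_\star[B]$ for a smooth map $\phi$ from a closed $j$-manifold $B$. By \cite{BT}, $B$ has a nonsingular algebraic model on which every real vector bundle is algebraic. On this model $\phi$ is homotopic to a regular map, by Theorem \ref{main}. Push-forward by a regular map preserves classes of algebraic cycles \cite[\S11.3]{BCR}.
\end{proof}

\section{Proof of Proposition \ref{exist}}
Put
\[
n=\dim V,\qquad L=c\,8^{kd},\qquad\Lambda=L^d,\qquad\mu=(k+1)2^k\leq4^k.
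\]

\begin{definition}
Let $b\in T$, and let $w=(w_1,\dots,w_l)$ be a list of vectors in $E$.
\begin{enumerate}
\item $\mcF(b,w)$ is the collection of forms
\[
x\mapsto F_i(w^\alpha,x,\dots,x),\qquad x\in V_\mC,
\]
indexed by $i$ and by the multisets $\alpha$ of fewer than $d_i$ elements of $\{1,\dots,l\}$. Its rank is denoted by $r(b,w)$.
\item A vector $u\in V_\mC$ is \emph{orthogonal} to $w$ if all members of $\mcF(b,w)$ vanish at $u$.
\end{enumerate}
\end{definition}

For the empty list we recover the $f_i$. All our lists will have length $<L$, so $\mcF(b,w)$ has at most $cL^{d-1}\leq\Lambda$ members. The next lemma is proved in Appendix \ref{rank}.

\begin{lemma}\label{tools}
\begin{enumerate}
\item For fixed $r$ and $l$, the condition $r(b,w)\geq r$ is open and semialgebraic.
\item If $w'_j=\sum_pa_{jp}w_p$ and the rows of $(a_{jp})$ are linearly independent, then $r(b,w')\geq r(b,w)$.
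\item Suppose $r(b,w)\geq r$. Then, in terms of real dimension,
\begin{align*}
\dim\{y\in V:r(b,(w,\one+y))<r-4\Lambda\}&<n-3\Lambda,\\
\dim\{u\in V_\mC:r(b,(w,u,\bar u))<r-4\Lambda\}&<2n-3\Lambda.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{claim}\label{point}
Suppose $r(b,w)\geq r>4\Lambda$.
\begin{enumerate}
\item Every nonempty subset of $V_\mC$ defined by at most $\Lambda$ complex polynomial equations contains a vector $u$ with $r(b,(w,u,\bar u))\geq r-4\Lambda$. In particular $u$ can be taken orthogonal to $w$.
\item Whenever $r(b,(w,u,\bar u))>0$, the members of $\mcF(b,w)$ have linearly independent differentials at $u$.
\end{enumerate}
\end{claim}

\begin{proof}
The subset in (1) has real dimension $\geq2n-2\Lambda$, so Lemma \ref{tools}(3) applies. The set of orthogonal vectors is nonempty since it contains $0$. The differentials in (2) are nonzero multiples of distinct linear members of $\mcF(b,(w,u,\bar u))$.
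\end{proof}

\subsection{Orthogonal vectors in families}
Mutually orthogonal solutions span a linear space of solutions. This allows us to glue local choices by a partition of unity.

\begin{lemma}\label{family}
Let $w$ be a list of fewer than $L-2\mu$ real-analytic semialgebraic maps $T\to E$, with $r(b,w(b))\geq r>4\Lambda\mu$ for all $b$. Then there is a real-analytic semialgebraic map $u:T\to V_\mC$ such that, for all $b$, the vector $u(b)$ is orthogonal to $w(b)$ and
\[
r\big(b,(w(b),u(b),\bar u(b))\big)\geq r-4\Lambda\mu.
\]
\end{lemma}

\begin{proof}
We proceed in stages $j=0,\dots,k$. At stage $j$ we choose a finite subset $\Theta_j$ of the circle, disjoint from the earlier ones. Cutting each factor of $T$ at $\Theta_j$ divides $T$ into closed boxes $Q$. We enlarge each $Q$ to a closed box $Q^+$ containing it in its interior, so slightly that no point lies in more than $2^k$ enlarged boxes of this stage. Thus a point lies in at most $\mu$ enlarged boxes in total.

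We define continuous semialgebraic maps $u_Q:Q^+\to V_\mC$ one at a time, keeping two properties.
\begin{enumerate}
\item[(a)] If $p$ of the maps constructed so far are defined at $b$, then the list formed by $w(b)$, their values and the conjugates of these values has rank $\geq r-4\Lambda p$.
\item[(b)] For $b\in Q$, the vector $u_Q(b)$ is orthogonal to the list formed by $w(b)$ and the $u_{Q'}(b)$, where $Q'$ runs over the boxes of earlier stages which contain $b$.
\end{enumerate}

Suppose the stages before $j$ are done. Given $b_0\in T$, let $Q_1,\dots,Q_p$ be the earlier boxes containing $b_0$. Take a neighbourhood $U$ of $b_0$ which lies in all the $Q_q^+$ and meets no other earlier box. By (a) and Lemma \ref{tools}(2), the list $w'=(w,u_{Q_1},\dots,u_{Q_p})$ has rank $>4\Lambda$ at $b_0$. By Claim \ref{point}, the equations $\mcF(b,w'(b))=0$ have a nonsingular solution at $b_0$. After shrinking $U$, the implicit function theorem extends it to a continuous nonsingular solution on $U$.

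Choose $\Theta_j$ so fine that each $Q^+$ of stage $j$ lies in one of these neighbourhoods. Treat these boxes in turn. On $Q^+$ we have a nonsingular solution of at most $2\Lambda$ real equations, and any solution of these equations satisfies (b). Let $Z\subset Q^+\times V_\mC$ be the set of pairs $(b,u)$ such that the choice $u_Q(b)=u$ would violate (a). This set is semialgebraic, and Lemma \ref{tools}(3) gives
\[
\dim Z<k+2n-3\Lambda\leq2n-2\Lambda.
\]
Lemma \ref{perturb} provides a continuous semialgebraic solution $u_Q$ whose graph avoids $Z$. This completes the construction of the $u_Q$.

Let $\chi_Q\geq0$ be a continuous semialgebraic function on $T$ which is positive exactly on the interior of $Q$, and put $u=\sum_Q\chi_Qu_Q$. A point $b$ has $k$ coordinates, so they all avoid one of the $k+1$ disjoint sets $\Theta_j$. Hence some $\chi_Q(b)$ is nonzero, and the rank bound follows from (a) and Lemma \ref{tools}(2).

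The boxes with $\chi_Q(b)\neq0$ belong to different stages. Expand $F_i(w^\alpha,u,\dots,u)$ by multilinearity. Each term vanishes, by (b) for the latest box occurring in it. So $u(b)$ is orthogonal to $w(b)$.

By Claim \ref{point}(2), $u$ is a nonsingular solution of $\mcF(b,w(b))=0$. Lemma \ref{perturb} approximates it uniformly by real-analytic semialgebraic solutions. By Lemma \ref{tools}(1) and compactness of $T$, a close enough approximation still satisfies the rank bound.
\end{proof}

\subsection{Construction of the net}
Starting from the empty list, we build a list stable under conjugation.

\begin{enumerate}
\item For each pair $\{\xi,-\xi\}$ of outer points in turn, use Claim \ref{point} to choose a constant vector $u_\xi$ orthogonal to the current list. Append $u_\xi$ and $u_{-\xi}=\bar u_\xi$. As long as the list lies in $V_\mC$, the point $b$ plays no role.
\item The linear forms $F_j(u^\gamma,\cdot)$ with outer indices $(j,\gamma)$ are now independent. For each outer index $(i,\beta)$, use Claim \ref{point} to choose a vector $v'_{i\beta}$ satisfying \eqref{dual} for all outer $(j,\gamma)$. Append it and its conjugate.
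\item By Lemma \ref{tools}(3), the pairs $(b,y)\in T\times V$ for which appending $\one+y$ lowers the rank by more than $4\Lambda$ form a semialgebraic set of dimension $<k+n-3\Lambda\leq n-c$. Using Lemma \ref{perturb}, replace the given solution by an arbitrarily $C^\infty$-close real-analytic semialgebraic solution $\phi$ whose graph avoids this set. Append $u_0=\one+\phi$.
\item For each pair $\{\xi,-\xi\}$ of inner points in turn, use Lemma \ref{family} to choose $u_\xi$ orthogonal to the current list. Append $u_\xi$ and $u_{-\xi}=\bar u_\xi$.
\end{enumerate}

There are at most $c\,7^{k(d-1)}$ outer indices. The lengths of all lists, including the auxiliary ones in Lemma \ref{family}, are therefore at most
\[
7^k+2c\,7^{k(d-1)}+2\mu\leq5c\,7^{k(d-1)}<L.
\]
The total loss of rank is at most
\[
4\Lambda\big(7^k\mu+c\,7^{k(d-1)}\big)\leq4\Lambda L=r_0(k,c,d).
\]
So every step is possible, and the final list has positive rank at every $b$.

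We check Definition \ref{net}. Property (1) holds by construction. The linear forms $F_j(u^\gamma,\cdot)$ are independent at every $b$. If $A(b)$ is the matrix with these rows, the columns of $A^*(AA^*)^{-1}$ give the maps $v_{i\beta}$ in (3).

Let $\gamma$ be a multiset in a cell, and suppose it contains an inner point. Among the inner pairs meeting $\gamma$, let $\{\xi,-\xi\}$ be the one treated last. Only one of $\xi,-\xi$ occurs in $\gamma$. Both $u_\xi$ and $\bar u_\xi$ are orthogonal to the list preceding them, since that list is stable under conjugation and the $F_j$ are real. That list contains the other entries of $u^\gamma$ and all the $v'_{i\beta}$. Hence $F_j(u^\gamma)=0$ if $|\gamma|=d_j$, and $F_j(u^\gamma,v'_{i\beta})=0$ if $|\gamma|=d_j-1$. Together with step (2), this proves property (4).

For property (2), it remains to consider a multiset in a cell with no inner point. Either it consists of outer points, and the same argument applies to step (1), or it consists of copies of $0$, and the required identity is $P_j(b,\phi(b))=0$. This proves Proposition \ref{exist}. \qed

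\section{Proof of Proposition \ref{newton}}\label{fourier}
Fix a net through $\phi$. Let $N$ be an integer tending to infinity. The constants in $O(\cdot)$ and the rates in $o(1)$ below depend only on $P$ and on the net.

\subsection{Weighted norms}
For $s\in\mR^k$, $\eta\in\mZ^k$ and an integer $e\geq0$ put
\[
\nu(s)=\sum_{j=1}^k\max(|s_j|,2|s_j|-1),\qquad
\omega_e(\eta)=\sum_{j=1}^k\max(|\eta_j|,2|\eta_j|-eN).
\]
Then $\omega_e(\eta)=eN\nu(\eta/eN)$ for $e\geq1$, and
\[
\omega_{e+e'}(\eta+\eta')\leq\omega_e(\eta)+\omega_{e'}(\eta').
\]
For a Fourier series $g=\sum_\eta g_\eta b^\eta$ define
\[
\|g\|_e=\sum_\eta|g_\eta|\exp(\rho\,\omega_e(\eta)).
\]
For vector valued $g$ we sum over the coordinates in a real basis. The norm $\|\cdot\|_0$ does not depend on $N$. We fix $\rho>0$ so small that it is finite for the real-analytic maps $u_\xi$ and $v_{i\beta}$.

These norms are invariant under conjugation, and $\|gg'\|_{e+e'}\leq\|g\|_e\|g'\|_{e'}$. Hence
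\begin{equation}\label{multi}
\|F_i(y_1,\dots,y_{d_i})\|_{d_i}=O\big(\|y_1\|_1\cdots\|y_{d_i}\|_1\big).
\end{equation}

Put $\eps=\exp(-\rho N)$. For $s\in N^{-1}\mZ^k$ let $M_s=\eps^{\nu(s)}b^{Ns}$, so that $\|M_s\|_1=1$. Then
\begin{equation}\label{defect}
\|M_{s_1}\cdots M_{s_e}\|_e=\eps^{\Delta(s_1,\dots,s_e)},\qquad
\Delta(s_1,\dots,s_e)=\sum_l\nu(s_l)-e\,\nu\Big(\frac1e\sum_ls_l\Big).
\end{equation}
The function $\max(|t|,2|t|-1)$ is convex and piecewise linear, with breaks at $-1,0,1$. So for points of $[-3,3]^k$ we have $\Delta\geq0$, with equality exactly when they lie in one cell.

Let $H_e$ be the space of complex trigonometric polynomials with frequencies $|\eta|_\infty\leq3eN$, equipped with $\|\cdot\|_e$. Put
\[
\mcX=H_1\otimes V,\qquad\mcY=\bigoplus_iH_{d_i},
\]
with the sum norm on $\mcY$. The leading forms of $P$ are constant, and the other coefficients have bounded frequencies. So for large $N$, substitution defines a polynomial map
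\[
\mcP:\mcX\to\mcY,\qquad\mcP(x)(b)=P(b,x(b)).
\]
It commutes with conjugation. By \eqref{multi}, its first and second derivatives are $O(1)$ on any ball of radius $O(1)$ about $0$.

\subsection{An approximate solution}
Write $[g]$ for the part of $g$ with frequencies $|\eta|_\infty\leq N$. If $\|g\|_0<\infty$ then $\|g-[g]\|_0\to0$. Define
\[
W=\sum_{\xi\in\Xi}u_\xi M_\xi,\qquad\one+x^0=\sum_{\xi\in\Xi}[u_\xi]M_\xi.
\]
By property (1) of the net, $x^0$ is a real element of $\mcX$. This is where we need the outer amplitudes to be constant. We have $\|W\|_1=O(1)$ and $\|W-\one-x^0\|_1=o(1)$. Also $x^0\to\phi$ in $C^\infty$, because $\nu(\xi)\geq1$ for $\xi\neq0$ and $\eps$ decays faster than any power of $N$.

\begin{claim}\label{small}
$\|\mcP(x^0)\|=o(1)$.
\end{claim}

\begin{proof}
By \eqref{multi} it is enough to estimate $F_i(W,\dots,W)$. This is a sum of $O(1)$ terms $F_i(u^\beta)\prod_{\xi\in\beta}M_\xi$. If $\beta$ lies in a cell, the term vanishes by property (2). Otherwise its norm is $o(1)$ by \eqref{defect}.
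\end{proof}

\subsection{Inverting the derivative}

\begin{claim}\label{split}
Let $e\geq2$ and $\eta\in\mZ^k$, $|\eta|_\infty\leq3eN$. Then $\eta/N=s+\sum_{\xi\in\beta}\xi$, where $\beta$ is a multiset of $e-1$ points of $\Xi$ lying in one cell with $s$. Moreover we can arrange that either $|s|_\infty\leq2$ or all points of $\beta$ are outer.
\end{claim}

\begin{proof}
We treat each coordinate $t=\eta_j/N$ separately, and by symmetry assume $t\geq0$.

If $t\leq e$, put $z=\min(e-1,\lfloor t\rfloor)$. This is a sum of $e-1$ numbers from $\{0,1\}$, and $s_j=t-z\in[0,1]$.

If $t>e$, put $z=\min(3e-3,\lfloor t\rfloor-1)$. This is a sum of $e-1$ numbers from $\{1,2,3\}$, and $s_j=t-z\in[1,3]$. If $s_j>2$ then $z=3e-3$, so all the summands equal $3$.
\end{proof}

\begin{lemma}\label{inverse}
For large $N$, the derivative $D=d\mcP(x^0)$ has a right inverse of norm $O(1)$.
\end{lemma}

\begin{proof}
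The norm of $\mcY$ is the $\ell^1$-norm in the basis $y_{i\eta}$, where $y_{i\eta}$ has $i$-th component $b^\eta/\|b^\eta\|_{d_i}$ and its other components are zero. Decompose $\eta$ by Claim \ref{split} with $e=d_i$. By \eqref{defect}, the $i$-th component of $y_{i\eta}$ equals $M_s\prod_{\xi\in\beta}M_\xi$.

For an index $(j,\gamma)$, let $\kappa_{j\gamma}$ be $d_j$ times the number of distinct orderings of $\gamma$. Define a linear map $S$ by
\[
Sy_{i\eta}=\begin{cases}
\kappa_{i\beta}^{-1}[v_{i\beta}]M_s&\text{if }|s|_\infty\leq2,\\
\kappa_{i\beta}^{-1}v'_{i\beta}M_s&\text{if }|s|_\infty>2.
\end{cases}
\]
In both cases the frequencies are at most $3N$. So $S$ maps $\mcY$ to $\mcX$, and $\|S\|=O(1)$.

Let $v$ denote $v_{i\beta}$ in the first case and $v'_{i\beta}$ in the second. By \eqref{multi}, up to an error of norm $o(1)$, uniformly in $\eta$, the $j$-th component of $DSy_{i\eta}$ is
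\[
\frac{d_j}{\kappa_{i\beta}}F_j(W,\dots,W,vM_s)
=\sum_{|\gamma|=d_j-1}\frac{\kappa_{j\gamma}}{\kappa_{i\beta}}\,F_j(u^\gamma,v)\,M_s\prod_{\xi\in\gamma}M_\xi.
\]
In the first case this is exactly the $j$-th component of $y_{i\eta}$, by property (3).

In the second case $\beta$ lies in a cell not containing $0$. By property (4), the terms for which $\gamma$ lies in such a cell add up to the $j$-th component of $y_{i\eta}$. For each remaining $\gamma$, the continuous function $s\mapsto\Delta(\gamma,s)$ is positive on the compact set $\{2\leq|s|_\infty\leq3\}$. So by \eqref{defect} the remaining terms have norm $O(\eps^\delta)$ for a fixed $\delta>0$.

The operator norm on an $\ell^1$-space is computed on the basis, so $\|DS-1\|=o(1)$. Then $S(DS)^{-1}$ is the required right inverse.
\end{proof}

Now restrict to the real parts of $\mcX$ and $\mcY$. Since $D$ commutes with conjugation, taking real parts of the values of the right inverse gives a real right inverse $R$ of norm $O(1)$. Put
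\[
\Psi(y)=y-\mcP(x^0+Ry).
\]
By Claim \ref{small}, $\tau:=\|\Psi(0)\|=o(1)$. For $\|y\|\leq1$ we have
\[
\|d\Psi(y)\|=\big\|\big(D-d\mcP(x^0+Ry)\big)R\big\|=O(\|y\|).
\]
So for large $N$, the map $\Psi$ is a contraction of the closed ball of radius $2\tau$ into itself. Its fixed point $y$ gives a real trigonometric polynomial $x=x^0+Ry$ with $\mcP(x)=0$ and $\|x-x^0\|_1=o(1)$.

Since $\omega_1(\eta)\geq\sum_j|\eta_j|$, every $C^p$-norm is bounded by a multiple of $\|\cdot\|_1$ which does not depend on $N$. Hence $x\to\phi$ in $C^\infty$. This proves Proposition \ref{newton}, and with it Theorem \ref{torus}. \qed

\section{Proof of Theorem \ref{systems}}\label{base}
Put $k=2m+1$.

\begin{lemma}\label{embed}
$B$ is biregularly isomorphic to a Zariski closed subset of $T$.
\end{lemma}

\begin{proof}
Embed $\mB$ in a projective space. For a subscheme $\zeta\subset\mB_\mC$ of length two, the pairs of quadratic forms $(q,q')$ whose restrictions to $\zeta$ are linearly dependent form a proper closed subset. Such subschemes form a variety of dimension $\leq2m<k$. So for general pairs $(q_j,q'_j)$, $1\leq j\leq k$, there is no $\zeta$ on which all $k$ pairs are dependent. We may take the pairs real, with all $q'_j$ positive definite, since such tuples are Zariski dense. Let
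\[
\Gamma=\{(z,t)\in\mB\times(\mP^1)^k:\ t_{j0}\,q_j(z)=t_{j1}\,q'_j(z)\ \text{ for all }j\}.
\]
The projection $\Gamma\to(\mP^1)^k$ is proper, and its nonempty geometric fibers are single reduced points. So it is a closed immersion. As the $q'_j$ have no real zeros, $\Gamma(\mR)$ is the graph of a regular map on $B$. Finally, $\mP^1(\mR)^k$ is biregular to $T$.
\end{proof}

We may thus assume that $B\subset T$ is the zero set of a real trigonometric polynomial $h$. A regular function on $B$ is a quotient $p/q$ of real trigonometric polynomials with $q$ nowhere zero on $B$ \cite[\S3.2]{BCR}. Rewriting it as $pq/(q^2+h^2)$, we make the denominator positive on $T$.

Let $q>0$ be a common denominator of the coefficients of $P$. Replace $P_i(b,x)$ by $q^{d_i}P_i(b,x/q)$, and the given solution $\phi$ by $q\phi$. The leading forms are unchanged, and all coefficients are now trigonometric polynomials.

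By the implicit function theorem, $\phi$ extends to a smooth solution on a neighbourhood of $B$ in $T$. Multiplying by a cutoff function, we get a smooth map $\phi_1:T\to V$ which extends $\phi$ and solves $P=0$ near $B$. Consider the system over $T$
\[
P_i(b,x)+h(b)y_i=0,\qquad(x,y)\in V\oplus\mR^c.
\]
Since $d_i\geq2$, it has the same leading forms and the same rank as $P$. It has the smooth solution $x=\phi_1$, $y=-P(b,\phi_1)/h$, where $y=0$ near $B$. This solution is nonsingular: on $B$ by assumption, and off $B$ because $h\neq0$.

By Theorem \ref{torus} it is a $C^\infty$-limit of trigonometric polynomial solutions $(x,y)$. The restrictions $x_{|B}$ are regular solutions of $P$ converging to $\phi$. \qed

\appendix

\section{Rank estimates}\label{rank}
We use two standard facts about complex varieties. The codimension of a closed cone is at least the codimension, within a linear subspace, of its intersection with that subspace. If polynomials have degree $\leq p$, where $p\geq1$, then their zero set has dimension at most that of the zero set of their homogeneous parts of degree $p$. The second fact is seen by intersecting the projective closure with the hyperplane at infinity.

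\begin{proof}[Proof of Lemma \ref{tools}]
(1) The forms of a given degree and of rank $<r$ form a Zariski closed cone, by semicontinuity of fiber dimension. The coefficients of a nontrivial combination vary in a compact projective space. So the condition $r(b,w)<r$ is closed and semialgebraic.

(2) Symmetric powers of an injective linear map are injective. So a nontrivial combination of members of $\mcF(b,w')$ is a nontrivial combination of members of $\mcF(b,w)$ of the same degree.

(3) Fix $q\in\{1,2\}$ and $a\in E^q$. We show that the complex algebraic set
\[
Y=\{y\in V_\mC^q:r(b,(w,a+y))<r-4\Lambda\}
\]
has codimension $>3\Lambda$. A combination of members of degree $e$ of $\mcF(b,(w,a+y))$ has the form
\[
g_y(x)=\sum\lambda_{i\alpha\beta}\,F_i\big(w^\alpha,(a+y)^\beta,x^e\big),\qquad|\alpha|+|\beta|+e=d_i,
\]
where $x^e$ stands for $e$ copies of $x$. Fix $e$ and $\lambda\neq0$, and let
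\[
\Sigma=\{(y,x)\in V_\mC^q\times V_\mC:dg_y(x)=0\}.
\]

We claim that $\Sigma$ has codimension $\geq r$. Let $p$ be the largest $|\beta|$ for which some $\lambda_{i\alpha\beta}$ is nonzero. If $p=0$ and $e=1$, then $g_y$ is a nontrivial combination of linear members of $\mcF(b,w)$. We may assume $r>0$, so this form is nonzero and $\Sigma$ is empty. Otherwise the equations of $\Sigma$ have degree $\leq p+e-1$ in $(y,x)$, and their part of that degree is
\[
e\sum_{|\beta|=p}\lambda_{i\alpha\beta}\,F_i(w^\alpha,y^\beta,x^{e-1},\cdot\,).
\]
Restrict this to the subspace $y_l=t_lx$, $1\leq l\leq q$. For general $t\in\mC^q$ we get the differential of a nontrivial combination of members of $\mcF(b,w)$ of degree $p+e$. Its zero set has codimension $\geq r$. The two facts above now give the claim.

Consequently, the points $y$ over which the fiber of $\Sigma$ has codimension $<r-4\Lambda$ form a set of codimension $>4\Lambda$. The set $Y$ is the union of these sets over finitely many $e$ and over $\lambda$ in a projective space of dimension $<\Lambda$. So $Y$ has codimension $>3\Lambda$.

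A complex algebraic set of dimension $D$ meets a real form of the ambient vector space in a set of real dimension $\leq D$. Apply this to $V\subset V_\mC$ with $a=\one$, and to $\{(u,\bar u)\}\subset V_\mC^2$ with $a=0$.
\end{proof}

\section{Perturbing solutions}

\begin{lemma}\label{perturb}
Let $K\subset T$ be compact and semialgebraic. Let $G(b,x)=0$ be $q$ polynomial equations in $x\in\mR^p$ whose coefficients are continuous semialgebraic functions on $K$. Let $u:K\to\mR^p$ be a continuous solution with $d_xG(b,u(b))$ onto for all $b$. Let $Z\subset K\times\mR^p$ be empty, or semialgebraic of dimension $<p-q$.
\begin{enumerate}
\item $u$ is a uniform limit of continuous semialgebraic solutions whose graphs avoid $Z$.
\item If $K=T$ and the coefficients are real-analytic, these solutions can be taken real-analytic. If moreover $u$ is smooth, they can be taken to converge in $C^\infty$.
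\end{enumerate}
\end{lemma}

\begin{proof}
Approximating a continuous right inverse, choose a $p\times q$ matrix $A(b)$ of real trigonometric polynomials such that $d_xG(b,u(b))A(b)$ is invertible on $K$. By the implicit function theorem and compactness, there are $\delta,\delta'>0$ with the following property. For $|y-u(b)|<\delta'$ there is a unique $t=t(b,y)\in\mR^q$ with $|t|<\delta$ and
\[
G(b,y+A(b)t)=0.
\]
The map $t$ is continuous and vanishes on the graph of $u$. In case (2) it is real-analytic.

Let $g$ be a real trigonometric polynomial map close to $u$, in the $C^\infty$ sense if $K=T$ and $u$ is smooth. For small $v\in\mR^p$ put
\[
u_v(b)=g(b)+v+A(b)\,t(b,g(b)+v).
\]
This is a solution close to $u$ with the required regularity. It is semialgebraic by the uniqueness of $t$. If its graph meets $Z$, then $v$ lies in
\[
\{z-g(b)-A(b)t:(b,z)\in Z,\ t\in\mR^q\}.
\]
This semialgebraic set has dimension $<p$, so there are arbitrarily small $v$ outside it.
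\end{proof}

\begin{thebibliography}{99}
\bibitem{BT} R. Benedetti and A. Tognoli, \emph{On real algebraic vector bundles}, Bull. Sci. Math. 104 (1980).
\bibitem{BW} O. Benoist and O. Wittenberg, \emph{The tight approximation property}, J. Reine Angew. Math. 776 (2021).
\bibitem{Birch} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A 265 (1962).
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem{BK87} J. Bochnak and W. Kucharz, \emph{Realization of homotopy classes by algebraic mappings}, J. Reine Angew. Math. 377 (1987).
\bibitem{BK99} J. Bochnak and W. Kucharz, \emph{The Weierstrass approximation theorem for maps between real algebraic varieties}, Math. Ann. 314 (1999).
\bibitem{BK22} J. Bochnak and W. Kucharz, \emph{On approximation of maps into real algebraic homogeneous spaces}, with an appendix by J. Koll\'ar, J. Math. Pures Appl. 161 (2022).
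\bibitem{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka and Z. Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.
\bibitem{Hot} J. Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.
\bibitem{KZ} D. Kazhdan and T. Ziegler, \emph{Extending weakly polynomial functions from high rank varieties}, arXiv preprint, 2018.
\bibitem{Kol} J. Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. 150 (1999).
\bibitem{Lang} S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. 55 (1952).
\bibitem{Thom} R. Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. 28 (1954).
\bibitem{Viro} O. Viro, \emph{Patchworking real algebraic varieties}, arXiv:math/0611382.
\end{thebibliography}

\end{document}
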